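# The stopping power of a screened Vlasov–Poisson plasma, with the Coulomb logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the stopping-power law for a small charge moving through a homogeneous plasma governed by the nonlinear screened Vlasov–Poisson system. The initial velocity is arbitrary, and the law holds during the whole slowing-down process. This solves a problem left open by Höfer and Winter. We also treat a repulsive point charge with the true Coulomb singularity. In that case we obtain the Bohr–Chandrasekhar friction formula, including the constant under the logarithm.

## 1. The problem and the result

Let $\phi(x)=e^{-|x|}/(4\pi|x|)$ on $\mathbb R^3$. We study

$$
\begin{gathered}
\partial_tF+v\cdot\nabla_xF+(E+P)\cdot\nabla_vF=0,\\
E=-\nabla\phi*\rho,\qquad \rho=\int(F-\mu)\,dv,\qquad P=-q\nabla\Phi(x-X(t)),\\
\dot X=V,\qquad \dot V=\alpha\,\mathrm{sgn}(q)\,E(t,X),\qquad X(0)=0,\quad V(0)=V_0 .
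\end{gathered}\tag{1.1}
$$

Here $\alpha>0$ is the charge-to-mass ratio and $|q|=\varepsilon$.

The background $\mu$ is a smooth radial probability density. We assume that $\mu(0)>0$ and that $\mu$ and all its derivatives decay exponentially. Write $\hat f(k)=\int e^{-ik\cdot x}f\,dx$ and

$$\Pi(z)=\int_0^\infty e^{ipz}p\,\hat\mu(p)\,dp,\qquad Z=1+\Pi .$$

We also assume the Penrose condition $\inf_{k,\ \mathrm{Im}\,z\ge0}|1+\hat\phi(k)\Pi(z)|>0$. It implies $Z\notin(-\infty,0]$. Maxwellians satisfy all these assumptions.

We consider two cases.

**Case I (smooth charge of either sign).** Here $q=\pm\varepsilon$ and $F_0=\mu$. As in [HW], $\hat\Phi>0$ and $|\Phi|+|\nabla\Phi|+|\nabla^2\Phi|\le Ce^{-c|x|}$.

**Case II (repulsive point charge).** Here $q=\varepsilon$, $\Phi=\phi$ and $F_0=\mu(v)(1-\zeta(x/\varepsilon))$. The cutoff $\zeta\in C_c^\infty(B_1;[0,1])$ equals $1$ on $B_{1/2}$.

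### Previous results

The stopping-power law goes back to Bohr [B] and Chandrasekhar [C]. The constant under the Coulomb logarithm has been computed by formal methods [KA, BPS].

Nonlinear Landau damping for the screened system without a charge is proved in [BMM, HNR]. With a point charge, the known results concern finite-mass plasmas [MMP], perturbations of the vacuum [PWY], and static screening [AW]. Bodineau and Le Bris [BL] derive friction and diffusion from a particle system, for a non-interacting gas, a smooth potential and dimension at least four.

To my knowledge, the best result on (1.1) is that of Höfer and Winter [HW]. In Case I, with $\varepsilon=1$ and compactly supported $\mu$, they prove $\dot V\sim-V/|V|^3$ for as long as the charge is much faster than every background particle. They point out the following open problems.

1. Velocities of order one. With a small charge, they write, linearization is formally possible, "but we are currently not able to treat this case rigorously".
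2. The singular potential $\Phi=\phi$, where the Coulomb logarithm should appear.
3. Backgrounds with only exponential decay.

We solve the first problem. We solve the second and third in the small-charge regime.

### Main theorem

In Case I put, with $\omega=k/|k|$,

$$\mathcal F(V)=-\frac1{(2\pi)^3}\int k\,(1+|k|^2)\hat\Phi(k)\,\frac{\mathrm{Im}\,Z(\omega\cdot V)}{\big||k|^2+Z(\omega\cdot V)\big|^2}\,dk. \tag{1.2}$$

In Case II put, with $\gamma$ Euler's constant,

$$\mathcal F(V)=-\frac1{4\pi}\int\mu(v)\frac{V-v}{|V-v|^3}\log\frac{8\pi|V-v|^2}{e^{\gamma}\varepsilon}\,dv+\frac1{16\pi^3}\int_{S^2}\omega\,\mathrm{Im}(Z\log Z)(\omega\cdot V)\,d\omega. \tag{1.3}$$

Let $L=\log(1/\varepsilon)$. Set $T_{\rm stop}=1/\varepsilon$ in Case I and $T_{\rm stop}=1/(\varepsilon L)$ in Case II.

**Theorem.** *Let $\sigma=1/5000$. There is an absolute constant $\kappa>0$ with the following property. Fix $\mu,\Phi,\zeta,\alpha$ and any $V_0\in\mathbb R^3$. For all sufficiently small $\varepsilon$, (1.1) has a solution on $[0,\varepsilon^{-1-\kappa}]$ in the sense of §2.1. Every such solution satisfies*

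$$|\dot V(t)-\alpha\varepsilon\mathcal F(V(t))|\le C\varepsilon(\varepsilon^\sigma+t^{-4}),\qquad 1\le t\le\varepsilon^{-1-\kappa}. \tag{1.4}$$

*Let $\dot{\mathcal V}=\alpha\varepsilon\mathcal F(\mathcal V)$ with $\mathcal V(0)=V_0$. Then, for $0\le t\le\varepsilon^{-1-\kappa}$,*

$$|V(t)-\mathcal V(t)|\le C\varepsilon^\sigma,\qquad |\mathcal V(t)|\le|V_0|e^{-ct/T_{\rm stop}}. \tag{1.5}$$

*The constants $c,C>0$ do not depend on $\varepsilon$.*

Thus the charge stops, up to a velocity $O(\varepsilon^\sigma)$, and stays stopped for a time much longer than $T_{\rm stop}$. By Newton's theorem, the leading term of (1.3) is Chandrasekhar's force $-L\,\mathcal C(V)$, where

$$\mathcal C(V)=\frac1{4\pi}\int\mu(v)\frac{V-v}{|V-v|^3}\,dv=\frac{V}{4\pi|V|^3}\int_{|v|<|V|}\mu\,dv .$$

We do not treat infinite times, unscreened interactions or attractive point charges. We neither prove nor use uniqueness.

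### Method

Our scheme resembles one that Egli and Gang [EG], building on [FGS], used for a particle in a Bose gas. One inverts the linear memory equation and freezes the particle at the observation time. One then compares the medium with the stationary response of the *fully coupled* frozen problem. Here we freeze the velocity, and near the charge the fully coupled frozen problem is Rutherford scattering.

The scheme needs a dispersive estimate for the perturbed medium. In our setting trajectories can focus or be trapped. We therefore prove dispersion only up to a stopping time, and use that estimate to show that few trajectories are ever stopped (§3). No derivative of the flow is needed.

## 2. Preliminaries

Write $f=F-\mu$, $\mathcal E=E+P$, $y=x-X(t)$ and $w=v-V(t)$. Then $|f|\le\|\mu\|_\infty$. The initial perturbation $f_0$ is supported in $|x|\le\varepsilon$, and $\|f_0\|_1\lesssim\varepsilon^3$.

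Fix a smooth radial probability density $\eta$ supported in $\frac12\le|x|\le1$. For $0<b\le\frac12$ put $\eta_b=b^{-3}\eta(\cdot/b)$ and $\phi_b=\phi*\eta_b$. Then

$$\|\nabla(\phi-\phi_b)\|_1\lesssim b,\qquad\|\nabla(\phi-\phi_b)\|_{6/5}\lesssim b^{1/2}. \tag{2.1}$$

To see this, let $\phi_C=1/(4\pi|x|)$ and $H_b=\phi_C-\phi_C*\eta_b$. Newton's theorem and the identity $(1-\Delta)(\phi-\phi_b)=-\Delta H_b$ give

$$\phi-\phi_b=H_b-\phi*H_b,\qquad \nabla H_b(x)=-\frac{x}{4\pi|x|^3}\int\eta(\xi)1_{|x|<b|\xi|}\,d\xi,\qquad\|H_b\|_1\lesssim b^2. \tag{2.2}$$

An *$\ell$-bump at $z$* is a scalar or vector $C^1$ function $\theta$, supported in $B(z,\ell)$, with $|\theta|+\ell|\nabla\theta|\le\ell^{-3}$. We have $|\nabla^j\phi_b|\lesssim(b+|x|)^{-1-j}e^{-|x|/2}$ for $j=1,2$. A partition of unity, dyadic in the unit ball and at unit scale outside it, therefore gives

$$\nabla\phi_b=\sum_jc_j\ell_j\theta_j,\qquad b\le\ell_j\le1,\qquad c_j\geq 0,\qquad\sum_jc_j\lesssim\log(1/b), \tag{2.3}$$

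where $\theta_j$ is an $\ell_j$-bump at some point $z_j$.

### 2.1 Solutions

A *solution* on $[0,T]$ has $\rho\in L^\infty(0,T;L^1\cap L^\infty)$ and continuous $E$. It satisfies the equations for $X,V$, and $F$ is constant along characteristics.

As in [MMP], let $h=\frac12|w|^2+\varepsilon\phi(y)$ in Case II. In Case I let $h=\frac12|w|^2$. Along characteristics,

$$\Big|\frac d{dt}\sqrt{2h}\Big|\le C(\varepsilon+\|E(t)\|_\infty). \tag{2.4}$$

So no characteristic reaches the singularity. Since $E$ is log-Lipschitz in $x$, the flow is well defined and preserves $dx\,dv$. Also, $F_0\le C_N(1+h)^{-N}$ for all $N$, uniformly in $\varepsilon$.

**Lemma 1.** *A local solution exists, and it can be continued as long as $\|E\|_\infty$ stays bounded. Every solution has $E\in C([0,T];L^{6/5}\cap L^\infty)$.*

*Proof.* By (2.4), $F$ decays rapidly in $v$, so the current $j=\int vF\,dv$ is bounded. From $\partial_t\rho+\operatorname{div}j=0$ and (2.1),

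$$\|E(t)-E(t')\|_\infty\lesssim b+|t-t'|\log(1/b).$$

Hence $E$ is log-Lipschitz in $(t,x)$. It is bounded in $L^1$, which gives the continuity claim.

For existence on $[t_0,t_0+\tau]$, consider the fields whose $L^\infty_t(L^1\cap L^\infty)$ norm and log-Lipschitz constant are at most $K$. They form a convex set that is compact for locally uniform convergence. Given such a field, solve for $X,V,F$ and form $-\nabla\phi*\rho$.

Along characteristics $\frac d{dt}f=-\mathcal E\cdot\nabla\mu$. If $(K+1)\tau\le1$, this identity and (2.4) bound $\|f\|_1$, $\|\rho\|_\infty$ and $\|j\|_\infty$ independently of $K$. So for large $K$ the map preserves the set. It is continuous, by continuous dependence for Osgood fields and dominated convergence. Schauder's theorem gives a solution.

If $\|E\|_\infty$ stays bounded, then (2.4) and the inequality $\|f(t)\|_1\le\|f_0\|_1+C\int_0^t(\varepsilon+\|f\|_1)$ keep the step $\tau$ bounded below on finite intervals. ∎

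### 2.2 The memory equation

Let $\chi=(1-\Delta)\Phi$. This is an exponentially decaying function in Case I and the Dirac mass in Case II. Put

$$\chi_X(t)=\chi(\cdot-X(t)),\qquad\nu=\rho+q\chi_X,\qquad S=-\mathcal E\cdot\nabla\mu=(\nabla\phi*\nu)\cdot\nabla\mu .$$

Along characteristics $\frac d{dt}f=S$. Define the nonlinear remainder $R$ by

$$\rho(t,x)=\int_0^t\!\!\int S(t-u,x-uv,v)\,dv\,du+R(t,x). \tag{2.5}$$

The integral is a space-time convolution $\mathcal K*\nu$, where $\hat{\mathcal K}(u,k)=-\hat\phi(k)|k|^2u\,\hat\mu(u|k|)$. Let $G=\mathcal K+\mathcal K*G$ be the causal resolvent kernel. Then

$$\rho=\rho_1+\rho_2,\qquad\rho_1=qG*\chi_X,\qquad\rho_2=R+G*R. \tag{2.6}$$

Set $E_i=-\nabla\phi*\rho_i$.

We use two published linear estimates, which hold under our assumptions on $\mu$ ([HNR, Theorem 2.1] and [HW, §2.2]):

$$\|G(u)\|_1\lesssim(1+u)^{-1},\qquad|G(u,x)|\lesssim(u+|x|)^{-4}. \tag{2.7}$$

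By scaling, $\hat G(u,k)=\hat\phi(k)|k|\,\Gamma_k(u|k|)$, where $\int_0^\infty e^{ipz}\Gamma_k(p)\,dp=-\Pi(z)/(1+\hat\phi(k)\Pi(z))$. The function $\Pi$ and all its derivatives are $O(\langle z\rangle^{-2})$. The Penrose condition therefore gives, for every $N$,

$$|\hat G(u,k)|\le C_N\frac{|k|}{1+|k|^2}\langle uk\rangle^{-N},\qquad\int_0^\infty\hat G(u,k)e^{iuk\cdot V}du=-\frac{\Pi(\omega\cdot V)}{|k|^2+Z(\omega\cdot V)}. \tag{2.8}$$

### 2.3 The bootstrap assumption

Put $\Lambda=\varepsilon^{-\kappa}$ and $M=\Lambda^3$. Until §7 we consider a solution on $[0,T]$, with $T\le\Lambda/\varepsilon$, such that

$$\|E(t)\|_\infty+\|E(t)\|_{6/5}\le\varepsilon\Lambda,\qquad|V(t)|\le|V_0|+1. \tag{B}$$

Constants in $\lesssim$ are independent of $\varepsilon$ and $T$. We write $A\lessapprox B$ if $A\lesssim\Lambda^nB$ for an absolute exponent $n$, independent of $\kappa$. Thus $L,M\lessapprox1$ and $T\lessapprox1/\varepsilon$. Only finitely many such exponents occur. We take $\kappa$ so small that they are absorbed by the fixed powers of $\varepsilon$ gained below.

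By (2.4), $\sqrt{2h}$ changes by $O(\Lambda^2)$ along each characteristic. Hence

$$F\le C_Nh^{-N}\quad\text{if }\sqrt{2h}\ge M/4,\qquad\text{and}\qquad\|\rho\|_\infty\lessapprox1. \tag{2.9}$$

In particular, velocities $|v|\ge M/2$ contribute only $O(\varepsilon^{10})$ to integrals of $F$, $\mu$ and $\nabla\mu$.

Let $Q$ run over the unit lattice cubes, and define

$$\|\psi\|_*=\Big(\sum_Q\sup_Q|\psi|^6\Big)^{1/6}.$$

**Lemma 2.** *For all $t\le T$, $z\in\mathbb R^3$ and $r>0$,*

$$\|\mathcal E(t)\|_{L^{6/5}(B(z,r))}\lessapprox\varepsilon\min(1,r^{1/2}),\qquad\big\|1_{B_r}*|\mathcal E(t)|\big\|_*\lessapprox\varepsilon r, \tag{2.10}$$

$$|P|+|E_1|\lesssim\varepsilon L|y|^{-2},\qquad\|E_1(t)\|_{6/5}\lesssim\varepsilon L. \tag{2.11}$$

*Proof.* The first bound follows from (B) and $|P|\lesssim\varepsilon|y|^{-2}e^{-c|y|}$.

For the second, let $r\le1$ and $z\in Q$. Then

$$\int_{B(z,r)}|\mathcal E|\lesssim\varepsilon re^{-c\,\mathrm{dist}(X,Q)}+r\|E\|_{L^{3/2}(3Q)},$$

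and $\|E\|_{3/2}\le\varepsilon\Lambda$. For $r\ge1$, apply the discrete Young inequality $l^3*l^{6/5}\subset l^6$ to the sequence $\int_Q|\mathcal E|$.

By (2.7), $\|\rho_1\|_1\lesssim\varepsilon L$. Since $\nabla\phi\in L^{6/5}$, this bounds $\|E_1\|_{6/5}$.

Suppose $\chi$ is the Dirac mass. Since $u+|x-X(t-u)|\gtrsim u+|y|$, (2.7) also gives $|\rho_1|\lesssim\varepsilon|y|^{-3}$. In $\nabla\phi*\rho_1$, use the $L^1$ bound on $B(X,|y|/2)$ and the pointwise bound outside it. This gives $|E_1|\lesssim\varepsilon L|y|^{-2}$. Convolution with an exponentially decaying $\chi$ preserves this bound. ∎

## 3. Dispersion up to a stopping time

Fix a time $s$, a time direction $\pm$, a point $z$, and a scale $\ell\in[\varepsilon^2,1]$. Consider the *bunch*

$$\mathcal B=B(z,\ell)\times B_M,\qquad\text{with the measure } dm=\ell^{-3}dx\,dv .$$

Let $\Psi_u(x,v)=(x(u),v(u))$ be the flow from time $s$ to time $s\pm u\in[0,T]$. Put

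$$\Omega_u(x,v)=(x(u)\mp uv(u),\,v(u)).$$

Both maps preserve $m$. Define

$$D(u)=\int_0^u\Big(1+\frac{u'}\ell\Big)|\mathcal E(s\pm u',x(u'))|\,du',\qquad\bar D=\min\big(1,\sup_uD(u)\big).$$

The *good set* is $\mathcal G=\{\bar D<1\}\cap\mathcal B$.

Differentiating $\Omega_u$ gives

$$\ell^{-1}|x(u)\mp uv(u)-x|+|v(u)-v|\le D(u). \tag{3.1}$$

So, while $D(u)<1$, a trajectory from $\mathcal B$ lies in the tube

$$\mathcal T_u=\{(x,v):|x\mp uv-z|\le2\ell,\ |v|\le2M\}.$$

Moreover, $\bar D$ depends only on this part of the trajectory:

$$\bar D=\int1_{D(u)<1}\,\frac{\ell+u}{\ell}\,|\mathcal E(s\pm u,x(u))|\,du. \tag{3.2}$$

**Lemma 3.**

(a) *For $\psi\ge0$,*

$$\int_{\mathcal B}1_{D(u)<1}\psi(x(u))\,dm\le\int_{\mathcal T_u}\psi(x)\,dm\lessapprox(\ell+u)^{-3}\int_{B(z,2M(\ell+u))}\psi\,dx.$$

(b) *Let $d_\ell(z)=\int_{\mathcal B}\bar D\,dm$. Then*

$$\|\mathcal E(s\pm u)\|_{L^{6/5}(\mathcal T_u,m)}\lessapprox\frac{\varepsilon}{(\ell+u)^{2}},\qquad\|\bar D\|_{L^{6/5}(\mathcal B,m)}\lessapprox\frac\varepsilon\ell,\qquad\|d_\ell\|_*\lessapprox\frac\varepsilon\ell .$$

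(c) *If $a$ is supported in $\mathcal B$ and $|a|+\ell|\nabla_xa|+|\nabla_va|\lesssim\ell^{-3}$, then*

$$\|a\circ\Omega_u-a\|_{L^1(dx\,dv)}\lesssim d_\ell(z).$$

*Proof.* (a) The first inequality is conservation of volume. For fixed $x$, the $v$-section of $\mathcal T_u$ has volume at most $C\min(M^3,\ell^3/u^3)$. It is empty unless $|x-z|\le2M(\ell+u)$.

(b) The first bound follows from (a) with $\psi=|\mathcal E|^{6/5}$ and from (2.10). For the other two, apply Minkowski's inequality to (3.2), then use (a) and the respective bound in (2.10). In each case the result is

$$\lessapprox\frac\varepsilon\ell\int_0^T\frac{du}{\ell+u}\lessapprox\frac\varepsilon\ell .$$

(c) On $\mathcal B$, (3.1) gives $|a\circ\Omega_u-a|\lesssim\ell^{-3}\bar D$. On the complement, conservation of volume gives

$$\int_{\mathcal B^c}|a\circ\Omega_u|=\int_{\mathcal B}\big(|a|-|a\circ\Omega_u|\big)\le\int_{\mathcal B}|a\circ\Omega_u-a|.\qquad∎$$

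For a backward bunch, $f(s,x,v)=f_0\circ\Psi_s+\mu(v(s))-\mu(v)$. Hence

$$|f(s)|\lesssim\bar D+1_{\mathcal G}|f_0\circ\Psi_s|\quad\text{on }\mathcal B. \tag{3.3}$$

Taking $\ell=1$ and using (2.9), we obtain

$$\sup_Q|\nu(s)|(Q)\lessapprox\varepsilon. \tag{3.4}$$

## 4. The nonlinear remainder

**Proposition 4.** *For $t\le T$ and every $\ell$-bump $\theta$ with $\varepsilon\le\ell\le1$,*

$$\Big|\int\theta R(t)\,dx\Big|\lessapprox(\varepsilon/\ell)^{7/6}.$$

*Moreover, $\|R(t)\|_1\lessapprox\varepsilon$.*

*Proof of the first bound.* Put $\lambda=\varepsilon/\ell$ and $a=\theta(x)\zeta(v/M)$. Use the backward bunch at time $t$ over the ball that supports $\theta$. Up to negligible velocity tails, (2.5) gives

$$\int\theta R(t)=\int af(t)\,dx\,dv-\int_0^t\!\!\int a(x+uv,v)\,S(t-u,x,v)\,dx\,dv\,du .$$

By Chebyshev's inequality and Lemma 3(b), the set $\mathcal B\setminus\mathcal G$ contributes $\lessapprox\lambda^{6/5}$ to the first integral.

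On $\mathcal G$, write $f(t)=f_0\circ\Psi_t+\int_0^tS(t-u)\circ\Psi_u\,du$. The initial datum contributes $O(\lambda^3)$. What remains is $\int_0^t\int\Delta_u\,S(t-u)\,dx\,dv\,du$, where

$$\Delta_u(x,v)=(a1_{\mathcal G})\circ\Psi_u^{-1}(x,v)-a(x+uv,v).$$

The function $\Delta_u$ is supported in $\mathcal T_u$, and $|\Delta_u|\le2\ell^{-3}$. By Lemma 3(b) and (c),

$$\|\Delta_u\|_{L^1(dx\,dv)}=\|a1_{\mathcal G}-a\circ\Omega_u\|_{L^1(dx\,dv)}\lessapprox\lambda .$$

Hence $\|\ell^3\Delta_u\|_{L^6(m)}\lessapprox\lambda^{1/6}$. By Hölder's inequality and Lemma 3(b), the remaining term is

$$\lessapprox\lambda^{1/6}\int_0^\infty\frac{\varepsilon\,du}{(\ell+u)^2}=\lambda^{7/6}.$$

*Proof of the second bound.* Let $\mathcal M=\sup_{s\le T}|\nu(s)|(\mathbb R^3)$, which is finite. Express $f(t)$ through characteristics in (2.5), and use the phase point at time $s$ as the integration variable. This gives

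$$\|R(t)\|_1\le\|f_0\|_1+\int_0^t\|S(s)-S(s)\circ\Omega_{t-s}\|_{L^1(dx\,dv)}\,ds,$$

where $\Omega$ now runs forward from time $s$.

We have $S(s,x,v)=\int\nabla\phi(x-z)\cdot\nabla\mu(v)\,\nu(s,dz)$. Replace $\phi$ by $\phi_{\varepsilon^2}$ and insert the cutoff $\zeta(v/M)$. By (2.1), this costs $O(\varepsilon^2\mathcal M)$ in $L^1$. Then (2.3) and Lemma 3(c) give

$$\|S(s)-S(s)\circ\Omega_{t-s}\|_1\lesssim\varepsilon^2\mathcal M+\sum_jc_j\ell_j\int d_{\ell_j}(z+z_j)\,|\nu|(s,dz).$$

By Hölder's inequality over the cubes, Lemma 3(b) and (3.4), the sum is

$$\lessapprox\varepsilon\Big(\sum_Q|\nu(s)|(Q)^{6/5}\Big)^{5/6}\lessapprox\varepsilon^{7/6}\mathcal M^{5/6}.$$

Since $T\lessapprox1/\varepsilon$, we conclude that

$$\sup_t\|R(t)\|_1\lessapprox\varepsilon^3+\varepsilon\mathcal M+\varepsilon^{1/6}\mathcal M^{5/6}.$$

On the other hand, (2.6) and (2.7) give $\mathcal M\lessapprox\varepsilon+\sup_t\|R(t)\|_1$. Absorbing the term $\varepsilon\mathcal M$ and using Young's inequality, we obtain $\mathcal M\lessapprox\varepsilon$. The claim follows. ∎

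**Corollary 5.** *For $\varepsilon\le b\le\frac12$,*

$$\|\nabla\phi_b*\rho_2(t)\|_\infty\lessapprox\varepsilon(\varepsilon/b)^{1/6},\qquad\|E_2(t)\|_{6/5}\lessapprox\varepsilon^{37/36}.$$

*Proof.* By (2.7), it suffices to prove these bounds with $R$ in place of $\rho_2$. The first follows from (2.3) and Proposition 4.

For the second, apply (2.3) to $\phi_\varepsilon$. Interpolation between $L^1$ and $L^\infty$ gives

$$\ell_j\|\theta_j*R\|_{6/5}\lessapprox\ell_j\,\varepsilon^{5/6}(\varepsilon/\ell_j)^{7/36}\le\varepsilon^{37/36}.$$

Finally, $\|\nabla(\phi-\phi_\varepsilon)*R\|_{6/5}\lessapprox\varepsilon^{3/2}$ by (2.1). ∎

## 5. The density on the collision scale

Proposition 4 gains nothing at the scale $\ell=\varepsilon$. There we compare with the frozen scattering problem. Set

$$\delta=\varepsilon^{1/400},\qquad u_1=\varepsilon\delta^{-4},\qquad u_0=\varepsilon^{-1/2}.$$

### 5.1 The frozen problem

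In Case II, let $g=\varepsilon/(4\pi)$ and consider $\dot y=w$, $\dot w=gy/|y|^3$. Let $W(y,w)$ be the limit of the velocity as time tends to $-\infty$. In Case I, let $W(y,w)=w$. Define

$$\rho_C(t,x)=\int\big[\mu(V(t)+W(y,w))-\mu(V(t)+w)\big]\,dw .$$

**Lemma 6.** *In Case II, with $J=y\times w$, the following hold.*

(a) $|W-w|\lesssim\varepsilon/|J|$ *and* $|\rho_C|\lesssim\min(1,\varepsilon/|y|)$.

(b) *If $y\cdot w\le0$, then $|W-w|\lesssim\varepsilon/(|y||W|)$.*

(c) *If $|W|\le M$, then $|\nabla_wW|\lessapprox\langle y/\varepsilon\rangle^4$.*

*Proof.* We have $|W|^2=|w|^2+2g/|y|$.

(a) The polar angle satisfies $dt/|y|^2=d\vartheta/|J|$, so $|W-w|\le\pi g/|J|$. Since $|W|\ge|w|$, the integrand of $\rho_C$ is $O(\langle w\rangle^{-5}\min(1,\varepsilon/|J|))$. Integrate in $w$.

(b) We have $(|y|^2)''\ge|W|^2$. So at backward time $u$ the squared distance is at least $|y|^2+\frac12|W|^2u^2$. Integrate the force.

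(c) The Runge–Lenz vector $A=w\times J+gy/|y|$ is conserved, so $A=W\times J-gW/|W|$. Solving for $W$, as in [DC], gives

$$W=-|W|\,\frac{gA+|W|\,A\times J}{g^2+|W|^2|J|^2}.$$

Divide the numerator and denominator by $g^2$ and differentiate, using $\big|\nabla_w|W|\big|\le1$. ∎

### 5.2 True trajectories near the charge

Fix $t$. Let $x(u),v(u),y(u),w(u),h(u)$ denote the values along a true characteristic at time $t-u$, for $0\le u\le\bar u:=\min(t,u_0)$. Symbols without an argument refer to $u=0$.

Call $(x,v)$ *regular* if

$$|J|=|y\times w|\ge\delta|y|\qquad\text{and}\qquad\sqrt{2h}\le M/2 .$$

For fixed $x$, the non-regular velocities with $\sqrt{2h}\le M/2$ have volume $\lessapprox\delta^2$. On a regular trajectory $h\ge\delta^2/2$. By (2.4), it satisfies $h/2\le h(u)\le2h$ and $|v(u)|,|w(u)|<M$.

**Lemma 7.** *A regular trajectory has the following properties.*

(a) $|y(u)|\gtrsim\delta u$ *for* $0\le u\le\bar u$.

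(b) *In Case II, $r_*:=\min_{[0,\bar u]}|y(u)|\gtrsim|J|/\sqrt h$ and $\int_0^{\bar u}|P|\,du\lesssim\varepsilon/|J|$.*

(c) *If $t\ge u_1$, then $|v(u_1)-V(t)-W(y,w)|\lesssim\delta$.*

*Proof.* In Case I all accelerations are $O(\varepsilon\Lambda)$. Since $|y-uw|\ge\delta u$, both (a) and (c) follow.

Consider Case II and write $r(u)=|y(u)|$. If $|y|\ge4Mu_0$, then $r\ge|y|/2$ throughout, and (a) and (b) are immediate.

Otherwise $r\le5Mu_0$. Repulsivity gives $y(u)\cdot P\ge\varepsilon\phi(y(u))$, so

$$\tfrac12(r^2)''\ge h(u)-C\varepsilon\Lambda r\ge h/4 .$$

Let $u_*$ minimize $r$ on $[0,\bar u]$. Then

$$r(u)^2\ge r_*^2+\tfrac h4(u-u_*)^2. \tag{5.1}$$

In particular $u_*\le2|y|/\sqrt h$.

By convexity, $r\le|y|$ on $[0,u_*]$. The force $P$ is central, so on this interval the angular momentum changes by at most $C\varepsilon\Lambda u_0|y|\le|J|/2$. Hence

$$r_*\sqrt h\gtrsim|J|\ge\delta|y|\gtrsim\delta u_*\sqrt h .$$

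Together with (5.1), this proves (a). It also gives $\int|P|\,du\lesssim\varepsilon/(r_*\sqrt h)$, which proves (b).

It remains to prove (c). If $|y|\ge\varepsilon\delta^{-2}$, then $\varepsilon/|J|\le\delta$, and (c) follows from (b) and Lemma 6(a).

If $|y|<\varepsilon\delta^{-2}$, then $u_*\lesssim\varepsilon\delta^{-3}$, so $u_*<u_1$ and $y(u_1)\cdot w(u_1)\le0$. By Lemma 6(b) and part (a),

$$|W(y(u_1),w(u_1))-w(u_1)|\lesssim\frac{\varepsilon}{\delta^2u_1}=\delta^2 .$$

The function $W$ is conserved by the frozen flow. Since $\nabla(\phi-\phi_C)$ is bounded, the true relative acceleration differs from the frozen one by $O(\varepsilon\Lambda)$. On $[0,u_1]$ we have $r/\varepsilon\lessapprox\delta^{-4}$ and $|W|^2=2h(u)+O(\varepsilon)$. By Lemma 6(c), $W$ therefore changes by $\lessapprox\delta^{-16}\varepsilon u_1=\varepsilon^2\delta^{-20}$. Finally, $|V(t-u_1)-V(t)|\lesssim\varepsilon\Lambda u_1$. ∎

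### 5.3 Comparison of the densities

**Proposition 8.** *For each $t\le T$ there is a function $\tilde\rho\ge0$ with*

$$\|\tilde\rho\|_\infty\lessapprox1,\qquad\sup_z\ \varepsilon^{-3}\int_{B(z,\varepsilon)}\tilde\rho\,dx\lessapprox\delta,$$

*such that $|\rho(t)|\le C\min(1,\varepsilon/|y|)+\tilde\rho$. If $t\ge u_1$, one can take $\tilde\rho=|\rho(t)-\rho_C(t)|$.*

*Proof for $t\ge u_1$.* By (2.9) and Lemma 6(a), only the averaged bound needs proof. We have

$$\rho-\rho_C=\int[F-\mu(V+W)]\,dv .$$

The region $\sqrt{2h}>M/2$ is negligible, by (2.9) and $|W|^2\ge2h$. The other non-regular velocities contribute $\lessapprox\delta^2$.

Put $s=t-u_1$ and $\ell=\varepsilon\delta^{-5}$. Let $\mathcal R$ be the image at time $s$ of the regular points over $B(z,\varepsilon)$. It lies in the bunch $B(z,\ell)\times B_M$, which we run backward from time $s$. By Lemma 7(c), conservation of volume and (3.3), it suffices to show that

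$$\delta^{-15}\int_{\mathcal R}\big(\bar D+1_{\mathcal G}|f_0\circ\Psi_s|\big)\,dm\lessapprox\delta. \tag{5.2}$$

Note that $\delta^{-15}m(\mathcal R)\lessapprox1$.

If $t\le u_0$, Lemma 7(a) shows that these trajectories start outside the support of $f_0$. If $t>u_0$, Lemma 3(a) shows that the $f_0$ term in (5.2) is $\lessapprox\delta^{-15}\varepsilon^3$.

Now measure $u$ backward from $s$. By Lemma 7(a), (B) and (2.11), trajectories from $\mathcal R$ satisfy

$$|\mathcal E|\le\frac{C\Lambda\varepsilon}{\delta^2(u_1+u)^2}+1_{u\ge1}|E_2|+1_{u\ge u_0/2}|\mathcal E| .$$

Insert this into (3.2). Since $\ell\ge u_1$, the first term contributes $\lessapprox\varepsilon/(\delta^2u_1)=\delta^2$ to $\bar D$, pointwise on $\mathcal R$.

By Lemma 3(a), Corollary 5 and (2.10), the contribution of the other two terms has $L^{6/5}(m)$ norm

$$\lessapprox\frac1\ell\Big(\varepsilon^{37/36}\int_1^\infty u^{-3/2}du+\varepsilon\int_{u_0/2}^\infty u^{-3/2}du\Big)\lesssim\delta^5\varepsilon^{1/36}.$$

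So the left side of (5.2) is $\lessapprox\delta^2+\delta^{-10}\varepsilon^{1/36}$. This is $O(\delta)$, because $11/400<1/36$.

*Proof for $t<u_1$.* By (2.4), $F\lesssim\langle v\rangle^{-6}$, so $|\rho|\lesssim1$. In Case I velocities have changed by $O(\varepsilon\Lambda u_1)$, so $|\rho|\lessapprox\varepsilon$.

In Case II we may assume $|y|\ge\varepsilon$, so that $\sqrt h\lesssim\langle v\rangle$. Non-regular velocities contribute $\lessapprox\delta^2$. For regular ones, $F=\mu(v(t))$ unless $r_*\le\varepsilon$. By Lemma 7(b),

$$|f|\lesssim\langle v\rangle^{-6}\big(|v(t)-v|+1_{r_*\le\varepsilon}\big)\lesssim\langle v\rangle^{-5}\big(\varepsilon/|J|+\varepsilon\Lambda u_1\big).$$

Integration in $v$ gives the claim. ∎

## 6. The force

Choose $b=\varepsilon\delta^{-1/2}$. By (2.2),

$$E=-\nabla\phi_b*\rho_1-\nabla H_b*\rho-\nabla\phi_b*\rho_2+\nabla\phi*H_b*\rho. \tag{6.1}$$

The third term is $\lessapprox\varepsilon\delta^{1/12}=\varepsilon^{1+1/4800}$ by Corollary 5. The fourth is $\lessapprox b^2$. Moreover,

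$$\big\||\nabla H_b|*\tilde\rho\big\|_\infty\lessapprox\varepsilon\delta^{1/3}+b\delta\lesssim\varepsilon\delta^{1/3}. \tag{6.2}$$

To see (6.2), use the supremum bound on $\tilde\rho$ at distances below $\varepsilon\delta^{1/3}$. At larger distances use its averaged bound, covering by balls of radius $\varepsilon$.

By (2.8), the first term of (6.1) is at most

$$C\varepsilon\int\frac{|k|\,|\hat\eta(bk)|}{(1+|k|^2)^2}\,dk\lesssim\varepsilon L .$$

Also $|\nabla H_b|*\min(1,\varepsilon/|y|)\lesssim\varepsilon L$, by rearrangement. Proposition 8 therefore gives

$$\|E(t)\|_\infty\lesssim\varepsilon L\qquad(0\le t\le T). \tag{6.3}$$

For $t\ge1$ it also gives

$$E(t,X)=E_{\rm far}+E_{\rm near}+O(\varepsilon^{1+\sigma}), \tag{6.4}$$

where $E_{\rm far}=-\nabla\phi_b*\rho_1(t,X)$ and $E_{\rm near}=-\nabla H_b*\rho_C(t,X)$.

### 6.1 The far field

In Fourier variables,

$$E_{\rm far}=-\frac q{(2\pi)^3}\int ik\,\hat\phi_b\hat\chi\int_0^t\hat G(u,k)\,e^{ik\cdot(X(t)-X(t-u))}\,du\,dk .$$

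Freeze the velocity by writing $X(t)-X(t-u)=uV(t)+O(\varepsilon\Lambda u^2)$. By (2.8), the resulting error is at most $C\varepsilon^2\Lambda\int(1+|k|^2)^{-2}dk$. Extending the $u$-integral to infinity costs $O(\varepsilon t^{-4})$.

For real $s$ we have $\Pi(-s)=\overline{\Pi(s)}$, and $\hat\chi$ is even. So the real part of the response in (2.8) cancels by symmetry, and

$$E_{\rm far}=-\frac q{(2\pi)^3}\int k\,\hat\eta(bk)\hat\chi(k)\frac{\mathrm{Im}\,Z}{||k|^2+Z|^2}\,dk+O(\varepsilon^2\Lambda+\varepsilon t^{-4}), \tag{6.5}$$

where $Z=Z(\omega\cdot V(t))$.

In Case I, $E_{\rm near}=0$ and $\hat\chi=(1+|k|^2)\hat\Phi\in L^2$. By Cauchy–Schwarz, replacing $\hat\eta(bk)$ by $1$ costs $O(\varepsilon b)$. This proves (1.4) on $[1,T]$ in Case I.

The one-dimensional marginal of $\mu$ is $\mu_1(s)=2\pi\int_{|s|}^\infty r\mu(r)\,dr$. Therefore

$$\mathrm{Im}\,Z(s)=-\pi\mu_1'(s)=2\pi^2s\,\mu(|s|),\qquad\frac1{(2\pi)^3}\int_{S^2}\omega\,\mathrm{Im}\,Z(\omega\cdot V)\,d\omega=\mathcal C(V). \tag{6.6}$$

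In Case II, $\hat\chi=1$. Split the radial integral in (6.5) at $K=b^{-1/2}$. Below $K$, replacing $\hat\eta$ by $1$ costs $O(b)$, and

$$\int_0^K\frac{k^3\,\mathrm{Im}\,Z}{|k^2+Z|^2}\,dk=\mathrm{Im}\int_0^K\frac{kZ\,dk}{k^2+Z}=\mathrm{Im}\,Z\,\log K-\tfrac12\mathrm{Im}(Z\log Z)+O(b).$$

Above $K$, the radial integral is $\mathrm{Im}\,Z\int_K^\infty\hat\eta(bk)\,dk/k+O(b)$. We evaluate it using

$$\hat\eta(k)=\int\eta(\xi)\frac{\sin k|\xi|}{k|\xi|}\,d\xi,\qquad\int_x^\infty\frac{\sin s}{s^2}\,ds=1-\gamma-\log x+O(x^2).$$

With $c_\eta=\int\eta(\xi)\log|\xi|\,d\xi$, the result is

$$\frac{E_{\rm far}}\varepsilon=-\mathcal C(V)\,(1-\gamma-\log b-c_\eta)+\frac1{16\pi^3}\int_{S^2}\omega\,\mathrm{Im}(Z\log Z)\,d\omega+O(\varepsilon^\sigma+t^{-4}). \tag{6.7}$$

### 6.2 The near field in Case II

The constant part of $\rho_C$ exerts no force. By (2.2), $E_{\rm near}=\int\eta(\xi)I(b|\xi|)\,d\xi$, where

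$$I(r)=-\frac1{4\pi}\int_{|y|<r}\int\frac y{|y|^3}\,\mu(V+W(y,w))\,dw\,dy .$$

Parametrize phase space by the incoming velocity $W$, the impact vector $\beta\perp W$, and the time $\tau$ along the orbit. Liouville's theorem gives $dy\,dw=|W|\,dW\,d^2\beta\,d\tau$.

Put $\beta_0=g/|W|^2$ and $p=(|\beta|^2+\beta_0^2)^{1/2}$. Then

$$|J|=|\beta||W|,\qquad|A|=|W|^2p,\qquad\frac{A}{|A|}\cdot\frac W{|W|}=-\frac{\beta_0}p .$$

Measure the polar angle $\vartheta$ from $A$. The identity $A\cdot y=|J|^2+g|y|$ reads

$$p\cos\vartheta=\beta_0+|\beta|^2/|y| .$$

So the orbit meets $B_r$ exactly when $p<r-\beta_0$. It then lies in $B_r$ for $|\vartheta|<\vartheta_r$, where

$$\sin\vartheta_r=\frac{|\beta|}{pr}\sqrt{(r-\beta_0)^2-p^2}.$$

Along this arc,

$$\int\frac{y}{|y|^3}\,d\tau=\frac{2\sin\vartheta_r}{|J|}\,\frac A{|A|}.$$

After integration over the direction of $\beta$, only the component along $W$ survives. We obtain

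$$I(r)=g\int\mu(V+W)\frac W{|W|^3}\,\Theta\Big(\frac{r|W|^2}g\Big)dW,\qquad\Theta(x)=\frac{1_{x\ge2}}x\int_1^{x-1}\frac{\sqrt{(x-1)^2-s^2}}s\,ds .$$

With $a=x-1$, the last integral equals $a\log(a+\sqrt{a^2-1})-\sqrt{a^2-1}$. Hence

$$\Theta(x)=\log(2x)-1+O(x^{-1/4})\qquad\text{for all }x>0 .$$

Since $|W|^{-5/2}$ is locally integrable and $(\varepsilon/b)^{1/4}=\delta^{1/8}$,

$$\frac{E_{\rm near}}\varepsilon=-\frac1{4\pi}\int\mu(v)\frac{V-v}{|V-v|^3}\Big(\log\frac{8\pi b|V-v|^2}\varepsilon+c_\eta-1\Big)dv+O(\delta^{1/8}). \tag{6.8}$$

In the sum of (6.7) and (6.8), the terms with $b$ and $c_\eta$ cancel, leaving (1.3). With (6.4), this proves (1.4) on $[1,T]$ in Case II.

## 7. End of the proof

**The force is a friction.** Put $\mathcal H=\alpha\varepsilon T_{\rm stop}\mathcal F$. On the ball $|U|\le|V_0|+1$, uniformly for small $\varepsilon$,

$$\|\mathcal H\|_{C^2}\le C,\qquad U\cdot\mathcal H(U)\le-c|U|^2. \tag{7.1}$$

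In Case I this follows from (1.2), (6.6), $\hat\Phi>0$ and $\mu(0)>0$. In Case II, $\mathcal F=-L\mathcal C+\mathcal F^0$, where $\mathcal F^0$ is smooth, odd and independent of $\varepsilon$. Moreover $U\cdot\mathcal C(U)\ge c|U|^2$ on the ball, so (7.1) holds again.

**Closing the bootstrap.** Assumption (B) holds strictly at $t=0$. If it holds on $[0,T]$, then (6.3), (2.11) and Corollary 5 give

$$\|E\|_\infty+\|E\|_{6/5}\le C\varepsilon L\le\tfrac12\varepsilon\Lambda .$$

Take $\kappa<\sigma$. Using (6.3) for $t\le1$, and (1.4) and (7.1) for $t\ge1$, we get

$$|V(t)|\le|V_0|+C\varepsilon L+C\varepsilon^{\sigma-\kappa}\le|V_0|+\tfrac12 .$$

By Lemma 1 and continuity, every solution satisfies (B) and extends up to time $\varepsilon^{-1-\kappa}$. This proves existence and (1.4).

**Comparison with the limiting equation.** The decay of $\mathcal V$ follows from (7.1). In the variable $\tau=t/T_{\rm stop}$, (1.4) and (6.3) give

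$$\frac{dV}{d\tau}=\mathcal H(V)+e_1+e_2,\qquad\|e_1\|_{L^\infty}\lesssim\varepsilon^\sigma,\qquad\|e_2\|_{L^1(d\tau)}\lesssim\varepsilon L .$$

By (7.1), there is $r_0>0$, independent of $\varepsilon$, such that

$$(U-U')\cdot(\mathcal H(U)-\mathcal H(U'))\le-\tfrac c2|U-U'|^2\qquad\text{for }U,U'\in B_{r_0}.$$

The curve $\mathcal V$ enters $B_{r_0/2}$ within a bounded $\tau$-time and stays there. Until that time, Grönwall's inequality gives $|V-\mathcal V|\lesssim\varepsilon^\sigma$. Afterwards the last inequality preserves this bound and keeps $V$ in $B_{r_0}$. This proves (1.5). ∎
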